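# Transfer matrix in the three-color problem: exact asymptotics for free boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of proper 3-colorings of a square lattice grows with the area at the rate given by Lieb's constant $W=(4/3)^{3/2}$. For free boundary conditions we determine the number itself, up to a factor tending to one. The $L\times M$ lattice has $(C+o(1))\,L^{1/4}\eta(iM/L)^{-1/2}\,W^{LM}\big(\tfrac{1+\sqrt2}{2}\big)^{L+M}$ colorings, where $\eta$ is Dedekind's function and $C>0$ is a constant. This proves, for square ice, the corner exponent and the shape dependence predicted by conformal field theory.

**Keywords:** transfer matrix, free boundary conditions, ice-type model, three-color problem, corner free energy

## 1. Introduction

Since the work of Kramers and Wannier [1], transfer matrices have turned lattice counting problems into eigenvalue problems. The largest eigenvalue gives the entropy per site. For square ice, or equivalently for 3-colorings of the square lattice, this entropy is $\ln W$ with $W=(4/3)^{3/2}$, as found by Lieb [2] (see [3] for a complete proof). When both sides of the lattice grow together, the number of configurations also depends on many other eigenvalues, and with free boundaries it depends on the eigenvectors as well.

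Let $\Omega(L,M)$ be the number of proper 3-colorings of the $L\times M$ lattice with free boundary conditions. Da Silva, Dahmen and Drugowich de Felício [4] computed $\Omega(L,L)$ for $L\le10$, along with its periodic analogues, and recovered $W$ numerically by extrapolating in $1/L^2$. The free case was the least accurate.

Conformal field theory predicts the true finite-size behavior. For central charge $c$, the corners of a rectangle should contribute a factor $L^{c/4}$ [5] and its shape a factor $\eta(iM/L)^{-c/2}$ [6,7], where $\eta(\tau)=e^{i\pi\tau/12}\prod_{j\ge1}(1-e^{2\pi ij\tau})$. Such formulas are theorems for determinantal models like spanning trees [8]. For the ice model, two points remained open:

1. The recent proofs of convergence of six-vertex heights to the Gaussian free field concern the plane [9,10] and fixed boundary heights [11]. They do not treat free boundaries or count configurations.
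2. Kleban and Zagier [12] derived the rectangle formula from modular symmetry, but they assumed a scaling form consisting of one even conformal block. On the lattice these assumptions have to be proved.

We prove the following result.

**Theorem.** *Let $\kappa=(1+\sqrt2)/2$. There is a constant $C>0$ such that*

$$\Omega(L,M)=\big(C+o(1)\big)\,\frac{L^{1/4}}{\eta(iM/L)^{1/2}}\;W^{LM}\,\kappa^{L+M}\tag{1}$$

*as $L,M\to\infty$, with any parities, uniformly for $M/L$ in compact subsets of $(0,\infty)$.*

Section 2 derives a functional equation obeyed by every eigenvalue of the transfer matrix, and Section 3 solves the smallest cases. Section 4 determines the top of the spectrum. Section 5 combines it with the symmetry $\Omega(L,M)=\Omega(M,L)$, following the idea of [12], to obtain (1).

## 2. The three-color problem and its commuting transfer matrices

### 2.1 Mapping onto the ice-type model

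Identify the colors with $\mathbb Z_3$ and put $N=L-1$. A column is given by its first color and its $N$ successive differences $\sigma_j=\pm1$. Let $T(\sigma,\sigma')$ count the columns with differences $\sigma'$ that can stand next to a given column with differences $\sigma$. Then

$$\Omega(L,M)=3\,\langle\mathbf 1|T^{M-1}|\mathbf 1\rangle,\tag{2}$$

where $\mathbf 1$ is the all-ones vector. The matrix $T$ is symmetric and primitive. It commutes with the reversal $P$ of the $N$ sites and with the flip $F:\sigma\mapsto-\sigma$. We write each nonzero eigenvalue as

$$|\lambda|=W^L\kappa\,e^{-\pi h/L}.\tag{3}$$

Let $R(u)$ act on two spins as $\sin(u+\gamma)$ if they are equal, and as $\sin u+\sin\gamma\cdot\Pi$ if they differ, where $\Pi$ exchanges them. Put $\check R=\Pi R$ and $K(u)=\cos(\gamma/2)+\sigma^x\sin u$. For imaginary parameters $v_j$, Sklyanin's matrix [13] is

$$D(u)=\mathrm{tr}_0\big[K_0(u+\gamma)R_{0N}(u-v_N)\cdots R_{01}(u-v_1)K_0(u)R_{01}(u+v_1)\cdots R_{0N}(u+v_N)\big].$$

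We use the following standard consequences of the Yang–Baxter, reflection and crossing relations ([13]; [14], Sections 2 and 4.1).

- The $D(u)$ commute, and $D(u)=D(u+\pi)=D(-u-\gamma)=D(\bar u)^\dagger$.
- Moving $\check R_{j,j+1}(v_{j+1}-v_j)$ from the right of $D$ to its left exchanges $v_j$ and $v_{j+1}$. Moving $K_1(v_1)$ in the same way changes the sign of $v_1$.
- Conjugation by $P$ replaces $(v_1,\dots,v_N)$ by $(-v_N,\dots,-v_1)$.

Let $u_*=(\pi-\gamma)/2$, $|+\rangle=(1,1)^t$ and $\mathcal T=\langle+|R_{0N}(u_*-v_N)\cdots R_{01}(u_*-v_1)|+\rangle$. The crossing relation $R(u)^{t_0}=\sigma_0^xR(2u_*-u)\sigma^x_0$ shows that $\mathcal T$ is Hermitian and that $D(u_*)=\cos^2(\gamma/2)\,\mathcal T^2$. We also note that, up to scalar factors,

$$R(u)\to e^{\mp i\gamma\,\sigma^z\otimes\sigma^z/2},\qquad K(u)\to\sigma^x\qquad(u\to\pm i\infty).\tag{4}$$

Unless stated otherwise, $\gamma=\pi/3$. All six weights of $R(u_*)$ are then $\sqrt3/2$. The ice rule says that the color differences around a square sum to zero, so $\mathcal T=(\sqrt3/2)^NT$ when all $v_j=0$.

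### 2.2 A cubic equation for the eigenvalues

Put $w=u-\pi/3$ and $X=\sin^2w$. Each joint eigenvalue $\Lambda(w)$ of the $D(u)$ is a real polynomial in $X$, with leading term $2(-X)^L$ by (4). Define

$$y=\frac{(1-X)\Lambda}{\mathcal D},\qquad \mathcal D=X\big(X-\tfrac14\big)\prod_{j=1}^N(\sin^2v_j-X).$$

Then $y(\pm i\infty)=2$, and evaluating $D(0)$ gives $y(\pm\pi/3)=(-1)^N$. A subscript $\pm$ will denote the shift $w\to w\pm\pi/3$.

For imaginary $u$, both $R(u)$ and $K(u)$ are $\nu(u)^{1/2}$ times a unitary matrix, where $\nu(u)=\sin(\gamma+u)\sin(\gamma-u)$. Also,

$$\Big|\frac{\mathcal D}{1-X}\Big|^2=\frac{\nu(u)^2\cos^2u}{|\cos(u+\gamma)|^2}\prod_j\nu(u-v_j)\nu(u+v_j).\tag{5}$$

With $a=|\sin u|^2$, the squared trace norm of $K(u+\gamma)$ is at most $4(\frac32+a)$. Hence

$$|y|^2\le\frac{4(\frac32+a)(\frac14+a)}{(\frac34+a)(1+a)}\le4$$

on the lines $\operatorname{Re}w=\pm\pi/3$. The maximum principle gives

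$$|y|\le2\qquad\text{for }\pi/3\le\operatorname{Re}w\le2\pi/3.\tag{6}$$

Next take $u=v_N$. We have $R(0)=\sin\gamma\cdot\Pi$ and

$$\mathrm{tr}_0\,K_0(u+\gamma)\check R_{0N}(2u)=2\sin(u+\gamma)\cos u\,K_N(u).\tag{7}$$

So $D(v_N)$ is $2\sin\gamma\sin(v_N+\gamma)\cos v_N$ times a product of two factors $K_N(v_N)$ and the factors $R_{Nj}(v_N\pm v_j)$, $j<N$. Compare this with (5), using $\nu(2u)=4\nu(u)|\cos(u+\gamma)|^2$. We find $y_-y_+=|y_-|^2=1$ at $w=v_N$. By the exchange relations the same holds at every $w=\pm v_j$.

The function $y_-yy_+-y_--y-y_+$ is even and has period $\pi/3$. For generic $v_j$ it has no poles:

- At $\pm v_j$, the pole of $y$ is cancelled by the zero of $y_-y_+-1$.
- At $0$, the double pole is cancelled because $y_-y_+-1$ is even and vanishes there.
- At $\pi/2$, where $y$ has a double zero, the pole is at most simple, and evenness removes it.

The function is therefore equal to its value at infinity. By continuity, for all $v_j$,

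$$y_-yy_+=y_-+y+y_++2,\qquad\text{equivalently}\qquad\frac1{1+y_-}+\frac1{1+y}+\frac1{1+y_+}=1.\tag{8}$$

Functional relations of this type for open chains at roots of unity are due to Nepomechie [15]. The same cubic occurs for the quartic oscillator [16].

For imaginary $w$, (8) reads $|y_+-1/y|=|1+1/y|$. Thus

$$1\le|y_\pm|\le1+2/y\qquad\text{if $w$ is imaginary and }y>0.\tag{9}$$

### 2.3 The homogeneous case

Let all $v_j=0$. The variable $x=\cos(3w/2)$ maps the strip $|\operatorname{Re}w|\le\pi/3$, modulo $w\to-w$, onto $\operatorname{Re}x\ge0$. We remove the poles of $y$ by writing

$$y=\Big(\frac{x+1}{x-1}\Big)^L\,\frac{x+2^{-1/2}}{x-2^{-1/2}}\;\varphi(x).\tag{10}$$

Then $\varphi$ is holomorphic, $|\varphi|\le2$, $\varphi(0)=1$ and $\varphi(\infty)=2$. Since $\Lambda(0)=(3/4)^L\lambda^2$, letting $w\to0$ gives

$$\varphi(1)=\lambda^2/(W^L\kappa)^2=e^{-2\pi h/L}.\tag{11}$$

The function $Y=y_-y_+-1$ is bounded and holomorphic on $|\operatorname{Re}w|\le\pi/6$. It vanishes at $0$ to order at least $2N$, because the zeros $\pm v_j$ merge there. Equation (8) gives

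$$Y(w+\tfrac\pi6)Y(w-\tfrac\pi6)=\big(1+y(w+\tfrac\pi2)\big)^2.$$

By (6), $|Y|\le3$ on the edges of this strip, and so

$$|Y(w)|\le3\,|\tan(3w/2)|^{2N}\qquad(|\operatorname{Re}w|\le\pi/6).\tag{12}$$

The point $w-\pi/3$ corresponds to $x=\sin(3w/2)$, and $Y=-1$ when $y_-=0$. Consequently, for real $\rho$ and for every zero $x_j$ of $\varphi$,

$$\big||\varphi(i\rho)|^2-1\big|\le3\Big(\frac{\rho^2}{1+\rho^2}\Big)^N,\qquad|1-x_j^{-2}|\le3^{1/N}.\tag{13}$$

The second inequality is automatic in the region $\operatorname{Re}x^2>1/2$, which (12) does not cover.

## 3. Some explicit examples

Call $\Lambda$ *zero-free* if it has no zero with $|\operatorname{Re}w|\le\pi/3$. In the homogeneous case, (9), (11) and the minimum principle show that a zero-free eigenvalue has $h\le0$.

For $L=1$ we have $T=(2)$ and $\Lambda=3-2X$, which is zero-free.

For $L=2$ the matrix $T=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$ has eigenvalues $3$ and $1$. The leading coefficient and the values at $w=0,\pi/3$ determine $\Lambda$. For $\lambda=3$ we get $\Lambda=2(X-\frac98)(X-\frac94)$, which is zero-free. The eigenvalue $\lambda=1$ has $h>0$ and is not zero-free.

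Section 4.4 also needs a second solution of (8) for $L=1$. In both cases the numerator $\mathcal N=(1+y)\mathcal D$ has no zero with real $w$, and $\mathcal NQ$ has period $\pi/3$ for the polynomial $Q$ shown.

| $\Lambda$ | $\mathcal N$ | $Q$ |
|---|---|---|
| $3-2X$ | $3X^2-\frac{21}4X+3$ | $X+\frac14$ |
| $\frac34+X$ | $\frac34$ | $1$ |

*Table 1. Two solutions of (8) for $L=1$.*

## 4. Finite-size effects in the spectrum

**Proposition.** *For large $L$, the eigenvalues of $T$ with $h\le\sqrt L$ have the following properties.*

*(a) Uniformly, $h=n-\frac1{24}+O(L^{-1/4})$ for an integer $n$, called the level.*

*(b) The largest eigenvalue has $n=0$, and all others have $n\ge1$.*

*(c) If $L$ is odd and the eigenspace is not orthogonal to $\mathbf 1$, then $\operatorname{sgn}\lambda=(-1)^n$.*

A quantity is *negligible* if it is $O(L^{-j})$ for every $j$. The sign $\simeq$ means equality up to a negligible term.

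### 4.1 The form of a large eigenvalue

The Poisson–Jensen formula, with a finite product over the zeros in $\operatorname{Re}x>0$, reads

$$\varphi(x)=\prod_j\frac{x_j-x}{x_j+x}\,\exp\Big[\frac{2x}\pi\int_0^\infty\frac{\ln|\varphi(i\rho)|}{x^2+\rho^2}\,d\rho\Big].\tag{14}$$

Take $x=1$. By (13), the positive part of the integral is $O(L^{-1/2})$. Hence $h\le\sqrt L$ implies $|h|=O(\sqrt L)$ and

$$\sum_j\frac{\operatorname{Re}x_j}{|1+x_j|^2}+\int_0^\infty\frac{\big|\ln|\varphi(i\rho)|\big|}{1+\rho^2}\,d\rho=O(L^{-1/2}).\tag{15}$$

Put $\rho_0=L^{3/8}$. By (13), a zero with $|x_j|\le\rho_0$ would have $|x_j|\ge\frac12$ and $|\arg x_j|\le\pi/3$. It would contribute at least a constant times $1/\rho_0$ to (15), which is impossible. So all $|x_j|>\rho_0$.

The part $\rho<\rho_0$ of the integral in (14) is negligible, together with its derivative, on $\operatorname{Re}x\ge0$, $|x|\le4$. This holds up to the imaginary axis because (12) and Cauchy's estimates also bound the derivatives of the density for $\rho\le5$.

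The rest of $\ln\varphi$ is a real odd function $\Psi$, holomorphic on $|x|<\rho_0$. By (15) and the inequality $|\cos j\theta|\le j|\cos\theta|$ for odd $j$, its $j$-th Taylor coefficient is $O(L^{-1/2}\rho_0^{1-j})$. With (11), this gives

$$\Psi(x)=-2\pi hx/L+O(L^{-5/4})\qquad(|x|\le4).\tag{16}$$

For $0<\operatorname{Im}w\le1$ define, with principal logarithms,

$$E(w)=L\ln\frac{x+1}{x-1}+\ln\frac{x+2^{-1/2}}{x-2^{-1/2}}+\Psi(x).$$

Then $E(w+2\pi/3)=-E(w)$, and $\ln y\simeq E$ for $|\operatorname{Re}w|\le\pi/3$.

### 4.2 The levels are integers

We evaluate one contour integral in two ways. This is a finite-$L$ version of the dilogarithm method of Klümper and Pearce [17].

Let $m_0=\lceil L/2\rceil$ and $\zeta=2\pi im_0$. Let $I=[-\frac\pi6,\frac\pi6]+i\varepsilon$, where $\varepsilon=L^{-2}$ for odd $L$ and $\varepsilon=\pi/(3L)$ for even $L$.

On $I$, the sign of $\operatorname{Re}E_+$ is opposite to that of $\operatorname{Re}w$, and its size is at least a constant times $L|\operatorname{Re}w|$. For $w=O(1/L)$,

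$$E_+=i\pi(L+1)-3Lw+o(1).$$

So $E_+$ crosses the imaginary axis at $\zeta+o(1)$ and stays away from the zeros of $1+e^{E_+}$. Let $\ell$ be the continuous branch of $\ln(1+e^{E_+})$ with $\ell\simeq E_+$ at the left end of $I$. At the right end, $\ell\simeq\zeta$.

On $I$ the function $y$ is exponentially large. One of the points $w\pm\pi/3$ lies in the strip $|\operatorname{Re}w|\le\pi/3$, and (8) gives $y_\mp\simeq1/y_\pm$ at the other. Therefore, together with first derivatives,

$$\ln(1+y)\simeq E,\qquad\ln(1+y_+)\simeq\ell,\qquad\ln(1+y_-)\simeq\ell-E_+-\zeta.\tag{17}$$

These three pieces join into one continuous branch. In the variable $z=e^{2iw}$, the function $1+y$ thus winds $2m_0$ times along the circle $|z|=e^{-2\varepsilon}$. On this circle write $\ln[z^{-2m_0}(1+y)]=\sum c_jz^j$. With $\omega=e^{2\pi i/3}$, define

$$\mathcal I=\frac1{2\pi i}\sum_{j\ge1}j\,c_jc_{-j}(\omega^j-\omega^{-j}).$$

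*Exact evaluation.* Let $g$ be the polynomial in $z^3$ of least degree, with $g(0)=3$, such that $f=g/(1+y)$ is holomorphic inside the circle. By (8), $f_-+f_+=yf$. So at each of the $m$ zeros $z_k$ of $f$ inside the circle,

$$f(\omega z_k)=-f(\bar\omega z_k).\tag{18}$$

These values are nonzero because $g$ is minimal. The winding number gives $m\equiv-2m_0\pmod3$.

Write $f=e^{H}\prod_k(1-z/z_k)$ and multiply the equations (18) together. Pairing $(k,l)$ with $(l,k)$ gives

$$\prod_{k,l}\frac{z_l-\omega z_k}{z_l-\bar\omega z_k}=(-\omega)^{m^2}.$$

For $3\nmid j$, the $j$-th coefficient of $H$ is $-c_j$, and $\sum_kz_k^j=jc_{-j}$. Hence $\sum_k[H(\omega z_k)-H(\bar\omega z_k)]=-2\pi i\mathcal I$. It follows that $e^{2\pi i\mathcal I}=\omega^{m^2}$, that is,

$$\mathcal I\in m_0^2/3+\mathbb Z.\tag{19}$$

*Asymptotic evaluation.* With $\chi=\sum c_jz^j$ we have $-8\pi^2\mathcal I=\oint(\chi_--\chi_+)\,d\chi$. Fold the circle onto $I$ and insert (17):

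$$-8\pi^2\mathcal I\simeq\int_I(\alpha\,d\beta-\beta\,d\alpha),\qquad\alpha=E-\ell+\tfrac23\zeta,\quad\beta=E_+-\tfrac13\zeta.$$

Let $E_l,E_r$ be the values of $E$ at the left and right ends of $I$. Then $E_+$ runs from $E_r$ to $-E_l$. Since $\int_{-\infty}^p\ln(1+e^{p'})\,dp'=p^2/2+\pi^2/6+O(e^{-\operatorname{Re}p})$,

$$\int_I\ell\,dE_+\simeq-\tfrac12(E_r-\zeta)^2-\tfrac{\pi^2}6-\zeta(E_l+E_r).$$

After an integration by parts, the terms containing $E_l$ and $E_r$ cancel, leaving

$$-8\pi^2\mathcal I\simeq\int_I(E\,dE_+-E_+\,dE)+\tfrac{\pi^2}3+\tfrac23\zeta^2.$$

Expand $E=\sum_{j\text{ odd}}e_j\xi^j$ with $\xi=e^{3iw/2}$. The last integral equals $-2\pi\sum_{j>0}(-1)^{(j-1)/2}j\,e_je_{-j}$. By (16),

$$e_1=4L+O(1),\qquad e_{-1}=-\pi h/L+O(L^{-5/4}),$$

while $e_j=O(L)$ and $e_{-j}=O(2^{-j}L^{-5/4})$ for $j\ge3$. The integral is therefore $8\pi^2h+O(L^{-1/4})$, and

$$\mathcal I=m_0^2/3-h-\tfrac1{24}+O(L^{-1/4}).\tag{20}$$

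Comparing (19) and (20) proves (a).

### 4.3 The lowest level

*Exactly one eigenvalue, counted with multiplicity, is zero-free.* Take the $v_j$ equal in pairs, with $v_N=0$ if $N$ is odd. Then $\mathcal D\ge0$ for imaginary $w$. By (9), a zero-free eigenvalue has $|y|\ge1$ on the edges of the strip. With Hurwitz's theorem, this shows that being zero-free is a closed condition. It is also open, so the number of zero-free eigenvalues does not depend on the pairs.

Let $v_1=v_2=v\to i\infty$. Put $S=(\sigma^z_1+\sigma_2^z)/2$ and $O=e^{i\gamma S\sigma_0^z}$. By (4), $D$ has two limits, up to scalar factors.

- At fixed $u$, it tends to the matrix for $N-2$ sites with $K_0(u)$ replaced by $OK_0(u)O^{-1}$. This multiplies the leading coefficient by $\cos2\gamma S$. For $S=\pm1$ the factor is negative, so such a limit cannot come from a zero-free eigenvalue.
- At $w=v+w'$, it tends to $\mathrm{tr}_0[R_{02}R_{01}O]$, with both $R$ evaluated at $w'+\pi/3$. For $S=0$ the eigenvalues are $\frac32-2\sin^2w'\pm\frac34$. The two zeros lie outside the closed strip for the upper sign and inside it for the lower sign.

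For $S=0$ the two limits account for all $L$ zeros in $X$, and they act on different sites. So the number of zero-free eigenvalues is the same for $N$ and $N-2$. By Section 3 it equals one.

*An eigenvalue with $n\le0$ has $n=0$ and is zero-free.* Use the variable $r=2L/x$, and put

$$J=\frac2\pi\int_0^\infty\ln^+|\varphi(2iL/r)|\,dr.$$

Let $B$ be $\varphi$ divided by the factor of (14) that comes from $\ln^+|\varphi|$. Then $|B|\le1$ and $B(0)=1$. By (14) and (16),

$$b:=-2LB'(0)=J+4\pi h+o(1),\qquad b\ge2\sum_j\operatorname{Re}r_j,$$

where $r_j=2L/x_j$.

Julia's lemma gives $B\ge(2r-b)/(2r+b)$ for $r>0$. Hence $y\ge\frac35e^r$ for $2b\le r<2L$. Equation (9) links the points $x=\sqrt{1+\rho^2}$ and $x=i\rho$. Their moduli have ratio $1+o(1)$ for $\rho>\rho_0$, and the range $\rho<\rho_0$ contributes negligibly to $J$. Using $|\varphi|\le2$ for $r<2b$, we obtain

$$J\le(1+o(1))\,\frac2\pi\Big(2b\ln2+\frac{10}3e^{-2b}\Big)+o(1)\le b+\frac{20}{3\pi}e^{-2b}+o(1).$$

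Thus $\frac\pi6-4\pi n\le\frac{20}{3\pi}e^{-2b}+o(1)$. This forces $n=0$ and $e^{2b}\le40/\pi^2+o(1)$, so that $\sum_j\operatorname{Re}r_j<0.36$.

For bounded $r$, (10) gives $|y|\le2e^{\operatorname{Re}r+o(1)}$ in the strip, and (6) gives $|y|\le2$ outside it. Apply Jensen's formula to $y(z)$ on the circle $|\xi|=\pi/(4L)$, recalling that $y=2$ at $z=0$. It yields $\frac43\ln(\pi/|r_j|)\le\frac43+o(1)$, and so $|r_j|>1.1$.

Hence no $r_j$ is real. Then $y>0$ for imaginary $w$, and (9) gives $|y|\ge1$ for imaginary $r$.

A nonreal zero comes with its conjugate, so it has $\operatorname{Re}r_j<0.18$. On the unit disc around $r_j$ we have $|ye^{-r/2}|\le2e^{0.59}+o(1)<4$. Schwarz's lemma gives $|y|<4\times0.18<1$ at $r=i\operatorname{Im}r_j$, a contradiction.

The zero-free eigenvalue has $h\le0$, and hence $n\le0$. This proves (b).

### 4.4 A selection rule for odd $L$

Let $N$ be even and let all $v_j=v$. We express the eigenvalue of $PF$ through $y$, and fix a sign by sending $v\to i\infty$.

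*An extra commuting operator.* Put $G_0=K_1(v)$, $G_N=K_N(v)$ and $G_j=\check R_{j,j+1}(2v)$ for $0<j<N$. Define

$$G=G_0(G_1G_0)\cdots(G_{N-1}\cdots G_0)\,P.$$

This operator is a multiple of a unitary, and it is proportional to $P$ at $v=0$. It commutes with $F$, and with $D(u)$ by the exchange relations.

Equation (7) gives $D(v)\propto G_0G_1\cdots G_N$. Since $PG_jP=G_{N-j}$ and non-adjacent $G_j$ commute, we have $G^2=(G_0\cdots G_N)^N\propto D(v)^N$. Here and below, $\propto$ hides only factors common to all eigenvectors.

These facts hold for every $\gamma$. Let $S=\frac12\sum_j\sigma_j^z$. By (4), $\mathcal T$ becomes proportional to $2\cos\gamma S$ as $v\to i\infty$. For $\gamma<\pi/N$ and large $|v|$ it is therefore definite, and so it is a polynomial in $D(u_*)$. By analyticity, $\mathcal T$ commutes with $D(u)$, $G$ and $F$ for all $\gamma$ and $v$.

Return to $\gamma=\pi/3$. By Rellich's theorem there is a joint eigenbasis that is analytic in $v\in i\mathbb R$. Follow a vector of this basis with $h\le\sqrt L$ at $v=0$. Its eigenvalue $\mu$ under $GF\mathcal T$ satisfies

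$$\mu^2\propto\Lambda(0)\,\Lambda(v-\pi/3)^N.\tag{21}$$

*A square root built from $y$.* For odd $L$, the estimates (17) hold for all $0<\varepsilon\le L^{-2}$. So at $v=0$ the polynomial $\mathcal N=(1+y)\mathcal D$ has no zero with $|\operatorname{Im}w|\le L^{-2}$. Outside a discrete set of $v$, it then has no zero in common with $\mathcal D\sin6w$.

Let $Q=\prod_{k=1}^d(X-\sin^2w_k)$ have the least degree for which $\mathcal NQ$ has period $\pi/3$. Outside a discrete set, its coefficients are meromorphic functions of $v$. As in Section 4.2, $f=\mathcal DQ$ satisfies

$$yf=f_-+f_+,\qquad f_+(w_k)=-f_-(w_k)\ne0.\tag{22}$$

Since $y(i\infty)=2$, the degree $L+1+d$ of $f$ is a multiple of 3. With $A(w)=\sin(w+\frac\pi3)/\sin(w-\frac\pi3)$, put

$$\Theta=\prod_k\frac{\sin(w_k+\frac\pi3)\sin(w_k+\frac\pi6)}{\sin w_k\,\sin(w_k-\frac\pi6)}\,A(w_k+v)^N\prod_{k<l}A(w_k+w_l).$$

Written out, the second equation in (22) is

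$$A(w_k)\frac{\sin^2(w_k+\frac\pi6)}{\sin^2(w_k-\frac\pi6)}\big[A(w_k-v)A(w_k+v)\big]^N\prod_{l\ne k}A(w_k-w_l)A(w_k+w_l)=1.$$

It says exactly that $\Theta$ is unchanged under $w_k\to-w_k$. So $\Theta$ is a rational function of the coefficients of $Q$ and of $e^{2iv}$, and it is meromorphic in $v$.

Multiply $\Theta$ by its copy with all signs reversed, and use (22) at $w=0$ and $w=v-\pi/3$. With (21), this gives

$$\Theta^2=\frac{Q(\pi/3)}{Q(0)}\Big(\frac{Q(v+\pi/3)}{Q(v-\pi/3)}\Big)^N\propto\mu^2.$$

For any two of our vectors, the ratios $\mu/\Theta$ therefore agree up to a sign independent of $v$.

When $\mathcal N$ has no real zero, we may take $|z_k|<1$, where $z_k=e^{2iw_k}$. Put $p_j=\sum_kz_k^j$. Dropping a phase that depends only on $N$ and on $d$ modulo 3,

$$\ln\Theta=\sum_{j\ge1}\frac1j\Big[(1-\omega^j)p_j-(\omega^j-\omega^{-j})\Big(\big(Ne^{2ijv}-(-1)^j\big)p_j+\frac{p_j^2-p_{2j}}2\Big)\Big].\tag{23}$$

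Only indices prime to 3 occur. For these, $-p_j$ is the $j$-th power sum of the zeros of $\mathcal N$ in $|z|<1$. So (23) is continuous in those zeros, even where $Q$ degenerates.

*The sign.* Let $v\to i\infty$. In $G$, each pair of spins crosses once, with exactly one of the two flipped. By (4), up to scalar factors,

$$GF\mathcal T\to2e^{i\pi S^2/3}\cos\frac{\pi S}3,\qquad D\to\frac32+2\Big(\frac34-X\Big)\cos\frac{2\pi S}3.$$

The zeros of $\mathcal N$ in $|z|<1$ tend to $0$ or to those in Table 1. There are two cases.

- If $3\nmid S$, we obtain the second row of the table. Then $\mu\to e^{i\pi/3}$ and $\Theta\to1$.
- If $3\mid S$, we obtain the first row, whose $Q$ has the root $z=(3-\sqrt5)/2$. Then $\mu\to2$ and
$$\Theta\to\frac{(1-\omega z)(1+\bar\omega z)}{(1-z)(1+\omega z)}=2e^{-i\pi/3}.$$

The limit of $\mu/\Theta$ is the same in both cases. Hence $\mu\propto\Theta$.

*Evaluation at $v=0$.* For $3\nmid j$ we have $jc_{-j}=p_j$ and $jc_j=p_j+2L+2\cos(\pi j/3)$. So (23) becomes

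$$\ln\Theta=-i\pi\mathcal I+\sum_{j\ge1}\epsilon_jc_{-j},$$

where $\epsilon_j$ is a fixed sequence of period 6.

Compare with the largest eigenvalue $\lambda_0$, whose quantities carry the index $0$. By (16) and (17), $\ln[(1+y)/(1+y_0)]$ is $O(L^{-1/2})$ for real $w$, and its derivative is polynomially bounded in $L$. Its negative-frequency part is then uniformly $O(L^{-1/2}\ln L)$. Evaluating that part at the sixth roots of unity shows that the two sums $\sum\epsilon_jc_{-j}$ differ by $o(1)$. By (20),

$$\mu/\mu_0=\Theta/\Theta_0=(-1)^n+o(1).$$

At $v=0$, the left side is $\lambda/\lambda_0$ times the eigenvalue of $PF$. That eigenvalue is $1$ for a vector not orthogonal to $\mathbf 1$. This proves (c).

## 5. Exact extrapolation: from the spectrum to the number of colorings

Put $Z(L,M)=\Omega(L,M)/(W^{LM}\kappa^{L+M})$. By (2) and (3), there are weights $a_\lambda\ge0$ such that the functions

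$$Z_o(L,t)=\sum_\lambda a_\lambda e^{-\pi ht},\qquad Z_e(L,t)=\sum_\lambda(\operatorname{sgn}\lambda)\,a_\lambda e^{-\pi ht}$$

equal $Z(L,M)$ at $t=M/L$, for odd and even $M\ge2$ respectively. We will not need to compute the weights. Aspect ratios always stay in compact sets.

### 5.1 Polynomial bounds

Since $h\ge-1$ for large $L$, the function $e^{-\pi t}Z_o(L,t)$ decreases in $t$. Also $|Z_e|\le Z_o$. Applying these facts in both directions gives

$$Z(L',M')=O\big(Z(L,M)\big)\quad\text{for odd $L,M$ and comparable }L'\ge L,\ M'\ge M.\tag{24}$$

Differentiating in $t$ gives

$$Z(L,M+2)-Z(L,M)=O\big(L^{-1}Z_o(L,M/2L)\big),\tag{25}$$

and likewise with $L$ and $M$ exchanged.

Let $\sigma=\limsup\ln Z(L,L)/\ln L$, taken over odd $L$. By (24), $\sigma<\infty$. We show that $\sigma\ge0$, using reflection positivity [18] in the diagonals.

Let $L$ be odd and let $\psi$ be the unit Perron vector of $T$. Weight each side of the square either by $1$ or by $\psi$ of its color differences. The diagonals cut the square into four triangles. Each triangle defines a symmetric matrix $\mathsf A_1$ or $\mathsf A_\psi$, indexed by the colorings of a half-diagonal. Hölder's inequality gives

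$$(3\lambda_0^N)^2=(\mathrm{tr}\,\mathsf A_1\mathsf A_\psi\mathsf A_1\mathsf A_\psi)^2\le\Omega(L,L)\,\mathrm{tr}\,\mathsf A_\psi^4.$$

Let $\Gamma(w)$ be the $N\times N$ array of matrices $R(w+\pi/3)$, contracted with $\psi$ on all four sides. Then $\mathrm{tr}\,\mathsf A_\psi^4=3(2/\sqrt3)^{N^2}\Gamma(0)$. Unitarity and crossing give $|\Gamma|\le|\sin w|^{N^2}$ on $\operatorname{Re}w=\pm\pi/3$.

The maximum principle, applied to $\Gamma\cdot(\tan\frac{3w}4/\sin w)^{N^2}$, yields $\Gamma(0)\le(4/3)^{N^2}$. So $\mathrm{tr}\,\mathsf A_\psi^4\le3W^{N^2}$. Since $\lambda_0\ge W^L\kappa$, we obtain $Z(L,L)\ge3/(W\kappa^2)$, and $\sigma\ge0$.

By (24), $Z_o(L,t)=O(L^{\sigma+\epsilon})$ for every $\epsilon>0$. Also by (24), $\sigma$ is the abscissa of convergence of $\sum_{L\text{ odd}}Z(L,L)L^{-s-1}$.

### 5.2 An approximate modular equation

Let $\alpha,\beta\in\{o,e\}$ denote parities. Define $Z^*_\beta$ by keeping only the terms of $Z_\beta$ with $h\le\sqrt L$ and replacing $h$ by $n-\frac1{24}$. Set $Z^*_\beta=0$ for small $L$. For real $t$, part (a) of the Proposition gives $Z^*_\beta-Z_\beta=O(L^{\sigma+\epsilon-1/4})$.

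For $\operatorname{Re}t>0$, $\operatorname{Re}s>\sigma$ and real $r$, put

$$\mathcal A_{\alpha\beta}(s,t)=\sum_{L\equiv\alpha}\frac{Z^*_\beta(L,t)}{L^{s+1}},\qquad\Phi_{\alpha\beta}(r,t)=\sum_{L\equiv\alpha}\frac{Z^*_\beta(L,t)}L\,e^{-(\ln(L\sqrt t)-r)^2}.$$

Let $t$ be real and $r\ge0$. By (25), up to an error $O(e^{(\sigma+\epsilon-1/4)r})$,

$$\Phi_{\alpha\beta}(r,t)=\frac12\int_1^\infty Z(\rho/\sqrt t,\rho\sqrt t)\,e^{-(\ln\rho-r)^2}\frac{d\rho}\rho,$$

where the two arguments of $Z$ are rounded to positive integers of parities $\alpha$ and $\beta$. Since $Z$ is symmetric, the difference $\Phi_{\alpha\beta}(r,t)-\Phi_{\beta\alpha}(r,1/t)$ is bounded by the same error.

For complex $t$, this difference is holomorphic and $O(e^{(\sigma+\epsilon)r})$. By the two-constants theorem it is $O(e^{(\sigma-\delta)r})$ on any given compact subset of $\operatorname{Re}t>0$, for some $\delta>0$. As $r\to-\infty$ it decays faster than any exponential. Now

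$$\int_{\mathbb R}\Phi_{\alpha\beta}(r,t)\,e^{-sr}dr=\sqrt\pi\,e^{s^2/4}\,t^{-s/2}\mathcal A_{\alpha\beta}(s,t).$$

Therefore $\mathcal A_{\beta\alpha}(s,1/t)-t^{-s}\mathcal A_{\alpha\beta}(s,t)$ continues holomorphically to $\operatorname{Re}s>\sigma-\delta$.

Put $\tau=it$, $k=\frac14-s$, $U=\eta^{1/2}\mathcal A_{oo}$ and $V=\eta^{1/2}\mathcal A_{eo}$. By parts (a) and (b), $U$ and $V$ are power series in $q=e^{i\pi\tau}$. By part (c), $\eta^{1/2}\mathcal A_{oe}=U(\tau+1)$. Since $\eta(-1/\tau)=(\tau/i)^{1/2}\eta(\tau)$, the pair

$$\mathcal L_k(U,V)=\Big(U(-1/\tau)-(\tau/i)^kU(\tau),\ \ V(-1/\tau)-(\tau/i)^kU(\tau+1)\Big)\tag{26}$$

continues holomorphically to $\operatorname{Re}s>\sigma-\delta$.

### 5.3 Solution of the modular equation

Let $\mathcal H$ be the Hilbert space of pairs of power series in $q$ that are square-integrable on the discs $\operatorname{Im}\tau>\frac13$ and $\operatorname{Im}\tau>\frac12$, respectively. Measure the two components of (26) in $L^2$ of the bounded domains

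$$\{\operatorname{Im}\tau>\tfrac13,\ \operatorname{Im}(-1/\tau)>\tfrac13\},\qquad\{\operatorname{Im}\tau>\tfrac13,\ \operatorname{Im}(-1/\tau)>\tfrac12\}.$$

Then $\mathcal L_k$ is a holomorphic family of bounded operators.

Equation (26) relates every point near the rim of either disc to a point well inside one of them:

- If $\frac13<\operatorname{Im}\tau\le\frac12$ and $|\operatorname{Re}\tau|\le\frac12$, then $\operatorname{Im}(-1/\tau)\ge\frac{12}{13}$. This controls $U(\tau)$ and $U(\tau+1)$.
- If $\frac12<\operatorname{Im}\tau\le1$ and $|\operatorname{Re}\tau|\le1$, then $\operatorname{Im}(-1/\tau)\ge\frac25$. This controls $V(\tau)$.

Hence $\|(U,V)\|$ is at most a constant times the sum of $\|\mathcal L_k(U,V)\|$ and the norm on smaller discs. Restriction to smaller discs is compact. So wherever $\mathcal L_k$ is injective, it is bounded below and has a local holomorphic left inverse.

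Because $\sigma\ge0$, we only need $\operatorname{Re}k\le\frac14$. Suppose that $\mathcal L_k(U,V)=0$. For $\tau$ near $e^{i\pi/3}$, pass successively through

$$V(\tau),\qquad U\Big(1-\frac1\tau\Big),\qquad U\Big(1-\frac1{\tau-1}\Big),\qquad V(\tau-1),$$

using (26) and the period 2. The factors combine to give

$$V(\tau)=e^{i\pi k/2}\,V(\tau-1).$$

Since $V$ has period 2, a nonzero solution requires $k\in\{0,-2,-4,\dots\}$.

For $k<0$, the functions $(\operatorname{Im}\tau)^{k/2}|U|$ and $(\operatorname{Im}\tau)^{k/2}|V|$ vanish at infinity and take equal values at points related by (26). Their overall maximum is therefore attained at an interior point. This is impossible, because their logarithms are strictly subharmonic. For $k=0$, the same reasoning shows that $U=V$ is constant.

Near $k=0$, write $(U,V)=(b/k)(1,1)+(U',V')$, with $U'=0$ at $q=0$. In terms of $(b,U',V')$, the operator becomes

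$$b\,\frac{1-(\tau/i)^k}k\,(1,1)+\mathcal L_k(U',V'),$$

which is holomorphic at $k=0$. For an element of its kernel at $k=0$, the same three steps give $V'(\tau)=V'(\tau-1)+i\pi b/2$. Periodicity forces $b=0$, and then $U'=V'=0$. So this operator also has a local holomorphic left inverse.

We conclude that $(U,V)$ continues holomorphically across the line $\operatorname{Re}s=\sigma$, except possibly for a simple pole at $s=\frac14$ with residue $\frac C2(1,1)$, where $C$ is a constant.

### 5.4 The asymptotic formula

We use two classical facts about a Dirichlet series $\sum b_LL^{-s}$ with $b_L\ge0$ [19].

- *Landau's theorem:* the series is singular at its abscissa of convergence.
- *The Wiener–Ikehara theorem:* if the series converges for $\operatorname{Re}s>1$ and continues across $\operatorname{Re}s=1$ except for a simple pole at $1$ with residue $b$, then $\sum_{L\le x}b_L\sim bx$.

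The series $\mathcal A_{oo}(s,1)$ has abscissa $\sigma$. Landau's theorem therefore forces $\sigma=\frac14$ and $C>0$. For real $t>\frac12$ and either parity $\alpha$, the Wiener–Ikehara theorem gives

$$\sum_{L\le x,\ L\equiv\alpha}L^{-1/4}Z_o(L,t)\sim\tfrac12C\,\eta(it)^{-1/2}\,x.\tag{27}$$

Together with (24), this shows that $Z_o(L,t)=O(L^{1/4})$ for every $t>0$. By (25), the terms of (27) then change by $O(1/L)$ from one to the next. Averaging over $x\le L\le(1+\epsilon)x$ and letting $\epsilon\to0$, we find

$$L^{-1/4}Z_o(L,t)\to C\,\eta(it)^{-1/2}.\tag{28}$$

Vitali's theorem extends (28) to all $t>0$, locally uniformly. This proves (1) for odd $M$. The right side of (1) is symmetric in $L$ and $M$, so (1) also holds for odd $L$.

Finally, let $L$ and $M$ be even. Let $Z^-=(Z_o-Z_e)/2$ be the contribution of the negative eigenvalues. The symmetry of $Z$ and (28) give

$$Z^-(L,M/L)=Z^-(M,L/M)+o(L^{1/4}).$$

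By part (b), every negative eigenvalue has $h\ge\frac12$. Fix $t$, and choose even $M$ with $M/L\to t_0<\min(t,1)$. Then

$$Z^-(L,t)\le Z^-(L,M/L)\le e^{-\frac\pi2(L/M-1)}Z_o(M,1)+o(L^{1/4}).$$

Letting $L\to\infty$ and then $t_0\to0$ gives $Z^-(L,t)=o(L^{1/4})$. This is locally uniform in $t$ because $Z^-$ decreases. So (28) holds for $Z_e$ as well, and the Theorem is proved. ∎

## 6. Conclusions

We have determined the number of 3-colorings of a large rectangle with free boundaries up to one constant. The exponent $1/4$ and the function $\eta^{-1/2}$ are those predicted in [5,6] for central charge one, and conformal invariance was not assumed in the proof.

For the quantity $W_L=(\Omega(L,L)/3)^{1/L^2}$ extrapolated in [4], the Theorem gives

$$\ln W_L=\frac32\ln\frac43+\frac{2\ln\kappa}L+\frac{\ln L}{4L^2}+\frac1{L^2}\ln\frac{C}{3\,\eta(i)^{1/2}}+o(L^{-2}).$$

The $1/L$ term is consistent with the best Bulirsch–Stoer parameter reported there, $0.5096$, which corresponds to a correction $L^{-1.02}$. The logarithmic term shows that no expansion in pure powers of $L$ holds for free boundaries.

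The unknown constant cancels in ratios. For example,

$$\frac{\Omega(2L,2L)}{\Omega(L,L)}\sim2^{1/4}\,W^{3L^2}\kappa^{2L},\qquad\frac{\Omega(L,2L)}{\Omega(L,L)}\sim2^{3/16}\,W^{L^2}\kappa^{L}.$$

The argument gives neither a closed form for $C$ nor a rate for the $o(1)$ in (1), and it does not treat periodic boundary conditions.
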